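\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}

\title[Fourier's law for rarely colliding disks]{A rigorous derivation of Fourier's law for a lattice of rarely colliding disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the nonlinear heat equation $\partial_tT=\nabla\cdot(\kappa\sqrt T\,\nabla T)$ from the Hamiltonian dynamics of the Gaspard--Gilbert model, a lattice of hard disks confined to dispersing cells. The limit is the one proposed by Gaspard and Gilbert: first the collisions between neighbors become rare, and then the lattice becomes large. The conductivity is positive, finite, and given by a Green--Kubo variational formula. The only randomness is in the initial condition.
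\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fourier's law states that heat flows against the temperature gradient, at a rate proportional to that gradient. It is a long-standing goal of statistical mechanics to deduce this law, with a formula for the conductivity, from the equations of motion of interacting particles. We refer to \cite{BLR} for a survey.

Dispersing billiards have supplied mechanical proofs of several other transport laws. These include diffusion \cite{BS}, viscosity \cite{BSp}, Ohm's law \cite{CELS} and, in work of Grigo \cite{G}, Haff's law for the cooling of an inelastic two-disk fluid. In each case the problem reduces to one particle on a planar table. Heat conduction, which \cite{G} singles out as the open case, admits no such reduction. Energy has to be handed on along a long array of particles. The system is then a semi-dispersing billiard of arbitrarily high dimension, for which no rates of mixing are available \cite{Sz}.

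Bunimovich, Liverani, Pellegrinotti and Suhov \cite{BLPS} introduced lattices of hard disks in which each disk is trapped in its own cell but can still hit its neighbors. Such a system transports energy without transporting mass. Gaspard and Gilbert \cite{GG1,GG2} proposed to derive Fourier's law for it in two steps. First, let the disks exceed by only a small amount $\epsilon$ the size at which neighbors can touch. As $\epsilon\to0$, their energies should converge to a Markov process of energy exchanges. Second, this process should obey a heat equation on large scales. As far as we know, both steps have remained open.

For the first step, Dolgopyat and Liverani \cite{DL} proved an analogous limit for a smooth system, namely weakly coupled geodesic flows. For billiards, a simplified ball--piston model was examined in \cite{BGNST}, an equidistribution theorem intended for this problem was proved in \cite{BNST}, and the first encounter of two small disks was treated in \cite{DN}. For the second step, the spectral gap of energy exchange processes was estimated by Grigo, Khanin and Sz\'asz \cite{GKS} for rates bounded from below, and by Sasada \cite{Sa1} for the actual rates. Two obstacles stand between the gap and a hydrodynamic limit. The process is not of gradient type \cite{Sa2,GG3}. Moreover its current grows like the power $3/2$ of the energy, so that it has no exponential moments.

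In this paper we carry out both steps for the square lattice model, whose cell is the finite horizon table of the two-disk fluid in \cite{BSp,G}. The following statement is made precise in Theorem~\ref{thm_main}.

\begin{theorem}[Fourier's law]
\label{thm_intro}
Consider the Gaspard--Gilbert model on a periodic lattice of side $N$ and dimension $1$ or $2$, started from a local equilibrium with a smooth positive temperature profile. Measure distance in units of $N$ and time in units of $N^2/\lambda_\epsilon$, where $\lambda_\epsilon$ is the multiple of $\epsilon^3$ defined in \eqref{eqn_flux}. As first $\epsilon\to0$ and then $N\to\infty$, the profile of the kinetic energy converges in probability to the solution of
\begin{equation}
\label{eqn_heat}
\partial_tT=\nabla\cdot\big(\kappa\sqrt T\,\nabla T\big),
\end{equation}
and the mean energy current converges to $-\kappa\sqrt T\,\nabla T$. The constant $\kappa$ is given by \eqref{eqn_kappa} and satisfies $0<\kappa\le\pi^{-1/2}$.
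\end{theorem}

Other derivations of heat equations start from stochastic dynamics \cite{KMP}, from coupled maps \cite{BK}, or from a harmonic chain driven by an external chaotic force \cite{CLO}. For a dilute gas, where energy travels with the particles, the Navier--Stokes--Fourier system is obtained in \cite{DHM} by way of the Boltzmann equation.

Our proof of the first step does not use standard pairs for the coupled system. We show in Section~\ref{sect_shadow} that sufficiently small random kicks, of polynomial size in $\epsilon$, can be added to the dynamics at no cost. Kicked trajectories shadow true ones, and the correspondence almost preserves volume. This relies only on convexity, and needs no hyperbolicity. Shadowing is a classical tool for random perturbations \cite{Ki}, and the determinant identity we use is a relative of Hill's formula \cite{BT}.

It then remains to understand a single kicked disk. The mixing estimates of \cite{Ch2,BDL} for billiard flows exclude corner points, see \cite{DeL}. We therefore prove what we need from the mixing of the billiard map, using the temporal distance function in the spirit of Dolgopyat \cite{D} and Chernov \cite{Ch2}.

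The second step rests on the observation that the exchange process preserves order. This gives a maximum principle, which removes the problem of large energies. We then combine the entropy estimates of \cite{GPV}, Varadhan's non-gradient method \cite{V,KL}, and an $H^{-1}$ argument as in \cite{CY}. The required description of closed forms is obtained by an expansion in Laguerre polynomials. It draws on the duality of \cite{KMP} and on the similar expansions used for exclusion processes \cite{KLO}.

\section{Description of the model}
\label{sect_model}

Fix $\frac12<\rho<\frac1{\sqrt2}$ and put $a=(\rho^2-\frac14)^{1/2}$. The cell $Q$ is the set of points of the square $[-\frac12,\frac12]^2$ at distance at least $\rho$ from its four vertices. It is bounded by four circular arcs, which meet at positive angles in the corners $\pm(\frac12-a)e_i$.

Let $d\in\{1,2\}$, $N\ge3$ and $\Lambda=(\Z/N\Z)^d$. For $d=1$ we think of a periodic row of cells in the plane. Each site $x\in\Lambda$ carries a disk of unit mass and diameter $2a+\epsilon$, with center $x+q_x$, $q_x\in Q$, velocity $v_x\in\R^2$ and energy $E_x=\frac12|v_x|^2$. The confinement is produced by fixed disks of radius $\rho-a-\frac\epsilon2$ at the vertices of the squares. All collisions are elastic. We speak of wall collisions and of pair collisions.

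For small $\epsilon$, pair collisions occur only across bonds $b=(x,y)$ with $y=x+e_i$. Thus the system is the billiard in the part of $Q^\Lambda$ where all of the functions
\begin{equation}
\label{eqn_psi}
\psi(q)=|q_x-o|-\rho,\qquad
\psi(q)=\tfrac1{\sqrt2}\big(|q_{x+e_i}+e_i-q_x|-2a-\epsilon\big)
\end{equation}
are nonnegative. Here $o$ runs over the vertices of the square. These functions are convex, are smooth near $Q^\Lambda$, and have gradients of unit length. The flow is defined almost everywhere and preserves Lebesgue measure and $|v|$.

Fix a smooth function $T_0$ on $\mathbb T^d$ with values in $[T_-,T_+]\subset(0,\infty)$. The initial distribution is the probability measure on the phase space with density proportional to
\begin{equation}
\label{eqn_initial}
\prod_{x\in\Lambda}\exp\big(-E_x/T_0(x/N)\big).
\end{equation}
The initial energies are then independent and exponential with means $T_0(x/N)$.

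Suppose the disks $x$ and $y=x+e_i$ touch. Let $s,s'$ be the distances, in the direction $e_i$, of their centers from the two facing corners. Then $s+s'=\epsilon+O(\epsilon^2)$, and the line of centers has direction $e_i+O(\epsilon)$. At depth $s$ the cell has width $4as+O(s^2)$. For independent uniform positions and given bounded velocities, the flux into contact is therefore
\begin{equation}
\label{eqn_flux}
\lambda_\epsilon\big[\big((v_x-v_y)\cdot e_i\big)_++O(\epsilon)\big],
\qquad
\lambda_\epsilon=\frac{16a^2}{|Q|^2}\int_0^\epsilon s(\epsilon-s)\,ds=\frac{8a^2\epsilon^3}{3|Q|^2}.
\end{equation}
Up to $O(\epsilon)$, the collision exchanges the $e_i$--components of the velocities. This leads to the \emph{exchange process} of \cite{GG1,GG2}. Its generator is $L=\sum_bL_b$, where
\begin{equation}
\label{eqn_generator}
L_bf(E)=\int_0^{2\pi}\!\!\int_0^{2\pi}(u_x-u_y)_+\,\big[f(E^{b,\xi})-f(E)\big]\,\frac{d\theta\,d\theta'}{4\pi^2}.
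\end{equation}
Here $u_x=\sqrt{2E_x}\cos\theta$ and $u_y=\sqrt{2E_y}\cos\theta'$, and $E^{b,\xi}$ results from $E$ by passing the energy $\xi=\frac12(u_x^2-u_y^2)$ from $x$ to $y$.

We need three known facts about a single particle in $Q$. Let $\cM=\partial Q\times(-1,1)$, with coordinates $z=(s,p)$, where $s$ is the arc length and $p$ is the tangential component of the outgoing unit velocity. The billiard map $\cF$ preserves the normalized Lebesgue measure $\mu$. The free path $\tau\le1$ has mean $\bar\tau$ and satisfies
\begin{equation}
\label{eqn_dtau}
d\tau=\cF^*(p\,ds)-p\,ds.
\end{equation}
There are constants $C$ and $\vartheta<1$ for which the following hold.
\begin{itemize}
\item[(B1)] An orbit segment of length $\ell$ contains at most $C(1+\ell)$ collisions.
\item[(B2)] For Lipschitz functions $f,g$ on $\cM$,
\[
|\mu(f\cdot g\circ\cF^k)-\mu(f)\mu(g)|\le C\vartheta^k\|f\|_{\rm Lip}\|g\|_{\rm Lip}.
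\]
\item[(B3)] Some solid rectangle in $\cM$ is crossed by a family $\Gamma^s$ of disjoint local stable manifolds and a family $\Gamma^u$ of disjoint local unstable manifolds. Each curve of $\Gamma^s$ meets each curve of $\Gamma^u$ exactly once. On the set of intersection points, identified with $\Gamma^s\times\Gamma^u$, the measure $\mu$ is nonzero and equivalent to a product measure. For $k\ge0$ the map $\cF^k$ is smooth on each curve of $\Gamma^s$, with image of length at most $C\vartheta^k$. The same holds for $\cF^{-k}$ on $\Gamma^u$.
\end{itemize}
Property (B1) holds because there are no cusps \cite[Chapter~2]{CM}. Properties (B2) and (B3) come from Young's construction \cite{Y}. Chernov \cite{Ch1} carried it out for tables with corner points under an additional hypothesis, which De Simoi and T\'oth \cite{DT} removed.

\section{Shadowing by kicked trajectories}
\label{sect_shadow}

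In Sections~\ref{sect_shadow}--\ref{sect_markov} we fix $N$ and two numbers $V,\bar t>0$, on which constants may depend. We put $t_*=\bar t/\lambda_\epsilon$. Let $\PP$ be the normalized Lebesgue measure on the part $\{|v|\le V\}$ of the phase space. It is invariant under the flow.

Regard $\cM$ as a torus by identifying $p=\pm1$. Fix a smooth, even, compactly supported probability density on $\R^2$ with nonnegative Fourier transform. Given a small $\delta>0$, put $m=\lceil\log^2\delta\rceil$. The \emph{kicked dynamics} differs from the true one as follows. At every $m$--th wall collision of a disk, its outgoing state $z\in\cM$ is replaced by $z+\delta\zeta$, and its speed is kept. The vectors $\zeta$ have the density just fixed, and are independent of each other and of the initial point. If a kick makes two disks overlap, the motion is stopped.

\begin{lemma}[Shadowing]
\label{lem_shadow}
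There is $K\ge5$ such that the following holds for $\delta=\epsilon^K$ and small $\epsilon$. The true and the kicked dynamics, both started from $\PP$, can be coupled so that, with probability at least $1-C\epsilon^5$, both run through the same sequence of collisions during $[0,t_*]$, without being stopped, and corresponding collision times and velocities differ by at most $\epsilon^5$.
\end{lemma}

\begin{proof}
\emph{Good trajectories.} Put $\beta=\epsilon^8$. Let $\mathcal B(\beta)$ be the set of phase points where either two of the functions \eqref{eqn_psi} are at most $\beta$, or one of them satisfies $\psi\le\beta$ and $|v\cdot\nabla\psi|\le\beta$. Then $\PP(\mathcal B(\beta))\le C\beta^2$ uniformly in $\epsilon$. For two walls of one cell this holds because the corners have positive angles. In the other cases it follows by integrating over one disk at a time.

A trajectory that is in $\mathcal B(\beta)$ at time $t$ stays in $\mathcal B(C\beta)$ during $[t,t+\beta]$. Indeed, the functions $\psi$ change by $O(\beta)$. So does $|v\cdot\nabla\psi|$, unless another of the functions vanishes in this interval, in which case two of them are $O(\beta)$ throughout.

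Call a true trajectory good if it avoids $\mathcal B(\beta)$ during $[0,t_*]$, if all $\psi$ exceed $\beta$ at the times $0$ and $t_*$, and if $|v|<V-\beta$. By invariance of $\PP$, the other trajectories have probability at most $Ct_*\beta\le C\epsilon^5$.

Let a good trajectory have collisions at times $t_1<\dots<t_l$ on the surfaces $\psi_1=0,\dots,\psi_l=0$, and put $t_0=0$, $t_{l+1}=t_*$. Each flight lasts at least $\beta/V$, so $l\le\beta^{-2}$. At each collision $|v\cdot\nabla\psi_i|>\beta$. Along a flight, every $\psi$ that vanishes at neither end exceeds $\beta$, since at an interior minimum $v\cdot\nabla\psi=0$.

\emph{A boundary value problem.} Fix the sequence $(\psi_i)$ and the values $\zeta$ of all kicks. Take as unknowns $Z=(q_0,v_0,(t_i,q_i,v_i)_{i=1}^l)$, where $(q_i,v_i)$ is the state of the whole system just after the $i$--th reflection. Let $(\hat q_i,\hat v_i)$ be this state after the kick, if there is one, and let it be $(q_i,v_i)$ otherwise. A kick changes the polar angle of $q_x-o$ and the angle between $v_x$ and $q_x-o$. This description defines it off the wall as well.

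With $\nu_i=\nabla\psi_i(q_i)$ and $R_i=1-2\nu_i\nu_i^T$, the equations of motion are $\Phi_i=0$ for $1\le i\le l$, where
\[
\Phi_i=\big(q_i-\hat q_{i-1}-(t_i-t_{i-1})\hat v_{i-1},\ \psi_i(q_i),\ v_i-R_i\hat v_{i-1}\big).
\]
Appending the initial and final positions gives a map between spaces of equal dimension,
\[
\cG_\zeta(Z)=\big(\Phi_1,\dots,\Phi_l,\ q_0,\ \hat q_l+(t_*-t_l)\hat v_l\big).
\]
We claim that at a good trajectory $Z$
\begin{equation}
\label{eqn_inverse}
\|D\cG_0(Z)^{-1}\|\le\beta^{-C}.
\end{equation}

Let $\dot Z$ be a vector with $|D\cG_0(Z)\dot Z|\le1$, and put $X=\max_i|\dot v_i|$. On $(t_i,t_{i+1})$ define $\eta(t)=\dot q_i-\dot t_iv_i+(t-t_i)\dot v_i$, where $\dot t_0=0$. Then $\eta(0)$ and $\eta(t_*)$ are $O(1)$. Write $H_i=D^2\psi_i(q_i)$, so that $H_i\ge0$ and $H_i\nu_i=0$. The linearized equations read
\begin{gather*}
\eta(t_i^-)=\dot q_i-\dot t_iv_{i-1}+O(1),\qquad \nu_i\cdot\dot q_i=O(1),\\
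\dot v_i=R_i\dot v_{i-1}-2(v_{i-1}\cdot H_i\dot q_i)\nu_i-2(v_{i-1}\cdot\nu_i)H_i\dot q_i+O(1).
\end{gather*}
The first line gives $\eta(t_i^+)=R_i\eta(t_i^-)+O(1)$. Since $R_i$ is orthogonal, $|\eta|\le C(1+l+t_*X)$. Using $|v_{i-1}\cdot\nu_i|>\beta$ we then get $|\dot t_i|+|\dot q_i|\le\beta^{-C}(1+X)$.

Now take the scalar product of the second line with $\eta(t_i^+)=\dot q_i-\dot t_iv_i$. The two terms containing $\dot t_i\,v_{i-1}\cdot H_i\dot q_i$ cancel, and
\[
\eta(t_i^+)\cdot\dot v_i-\eta(t_i^-)\cdot\dot v_{i-1}
=2|v_{i-1}\cdot\nu_i|\;\dot q_i\cdot H_i\dot q_i+O\big(\beta^{-C}(1+X)\big).
\]
The first term on the right is nonnegative. During the $i$--th flight $\eta\cdot\eta'$ increases by $(t_{i+1}-t_i)|\dot v_i|^2$. Summing over $[0,t_*]$ gives $\beta X^2/V\le\beta^{-C}(1+X)$, which proves \eqref{eqn_inverse}.

On the ball of radius $\beta^3$ about $Z$ we have $\|D^2\cG_0\|\le\beta^{-C}$ and $\|\cG_\zeta-\cG_0\|_{C^1}\le\beta^{-C}\delta$. None of these exponents depends on $K$. For $K$ large, the contraction principle shows that $\cG_0$ and $\cG_\zeta$ are injective on a ball of radius $\beta^{C'}$ about $Z$, and that this ball contains a point $Z'$ with
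\[
\cG_\zeta(Z')=\cG_0(Z),\qquad |Z'-Z|\le\beta^{-C}\delta\le\sqrt\delta.
\]
The point $Z'$ is an actual kicked trajectory. Its collisions are transversal, so by convexity the functions $\psi$ that vanish at the ends of a flight are positive inside it. All other $\psi$ exceed $\beta/2$.

\emph{Volume.} Let $\Xi_\zeta$ map the initial point of $Z$ to that of $Z'$. It is injective on the set of all good initial points. Indeed, the image determines $Z'$ and the sequence $(\psi_i)$, and $\cG_0$ is injective near $Z'$.

On the manifold $\{\Phi_1=\dots=\Phi_l=0\}$, consider the map from $(q_0,v_0)$ to the initial and final positions. By Schur's determinant formula, its Jacobian is $|\det D\cG_\zeta|$ divided by the modulus of the determinant of $(\Phi_i)$ with respect to $(t_i,q_i,v_i)_{i\ge1}$. The latter matrix is block triangular, so the Jacobian equals
\begin{equation}
\label{eqn_hill}
|\det D\cG_\zeta|\ \Big/\ \prod_{i=1}^l|\hat v_{i-1}\cdot\nu_i|.
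\end{equation}
The Jacobian of $\Xi_\zeta$ is the ratio of the values of \eqref{eqn_hill} at $(0,Z)$ and at $(\zeta,Z')$. By \eqref{eqn_inverse}, $D\cG_0(Z)^{-1}D\cG_\zeta(Z')=1+O(\beta^{-C}\delta)$, and this matrix has size at most $\beta^{-3}$. Each factor of the product changes by a relative amount $O(\beta^{-C}\delta)$. Hence for $K$ large the Jacobian of $\Xi_\zeta$ is $1+O(\epsilon^5)$.

So for every $\zeta$ the image under $\Xi_\zeta$ of $\PP$, restricted to good points, is at most $(1+C\epsilon^5)\PP$. Conditionally on $\zeta$, we can therefore couple two points of law $\PP$ so that with probability $1-C\epsilon^5$ the second is the image of the first.
\end{proof}

\section{Dynamics of a kicked disk}
\label{sect_disk}

Consider one kicked particle of unit speed in $Q$. Let $z_k\in\cM$ be its outgoing states, after the kick if there is one, and let $t_k$ be the collision times, so that $t_{k+1}=t_k+\tau(z_k)$. The estimates of this section are uniform in $z_0$, in $t_0\in[-1,0]$, and in the index $k_0\in[1,m]$ of the first kick. Since kicks are $m$ collisions apart, (B1) holds for kicked orbits too.

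On $L^2(\mu)$ define $\cK f(z)=\EE f(z+\delta\zeta)$. This operator is self-adjoint with $0\le\cK\le1$. Its kernel has Lipschitz norm $O(\delta^{-3})$. For $\omega\in\R$ define the unitary operators
\[
U_\omega f=e^{i\omega\tau}\,f\circ\cF,\qquad \cU=U_\omega^m.
\]
The number $\vartheta^m$ is smaller than any power of $\delta$ as $\delta\to0$. Hence (B2) shows that, for small $\delta$,
\begin{equation}
\label{eqn_kernel}
\text{the kernel of $\cK U_0^m\cK$ lies between $1-\delta$ and $1+\delta$.}
\end{equation}
This takes care of the states $z_k$. To control the times $t_k$ we use (B3).

\begin{lemma}[Random quadrilaterals]
\label{lem_quad}
There is a random quadrilateral, with sides alternately on curves of $\Gamma^s$ and $\Gamma^u$, such that each vertex has a bounded density with respect to $\mu$, and the signed area $\mathcal A=\oint p\,ds$ has a bounded density on $\R$.
\end{lemma}

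\begin{proof}
Choose $\gamma_1,\gamma_2\in\Gamma^s$ and $\gamma_1',\gamma_2'\in\Gamma^u$ independently, according to the factors of the product measure in (B3). The four vertices have absolutely continuous laws. Both families are linearly ordered and the factors have no atoms. So almost surely the curves between $\gamma_1'$ and $\gamma_2'$ have positive measure.

Fix $\gamma_1,\gamma_1',\gamma_2'$. Restrict $ds\,dp$ to the intersection points lying between $\gamma_1'$ and $\gamma_2'$, and project it to $\Gamma^s$. The resulting measure $\mu'$ is equivalent to the law of $\gamma_2$. The area $\mathcal A$ is monotone in $\gamma_2$, and changes over an interval by at least the $\mu'$--measure of that interval. Hence the law of $\mathcal A$ is absolutely continuous. Finally, condition on the event that each of the five densities, evaluated at the corresponding random variable, is below a large constant.
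\end{proof}

\begin{lemma}[Uniform contraction]
\label{lem_contraction}
There is $c>0$ such that for small $\delta$ and $\delta\le|\omega|\le\delta^{-2}$
\[
\|\cK\,\cU\,\cK\,\cU\,\cK\|\le1-c\min(1,\omega^2).
\]
\end{lemma}

\begin{proof}
Let $\|f\|=1$ and $\|\cK\cU\cK\cU\cK f\|=1-\gamma$. Put $g=\cU\cK f$ and $g^-=\cU^{-1}\cK\cU\cK g$. Every $h$ satisfies $\|h-\cK h\|^2\le\|h\|^2-\|\cK h\|^2$. Taking $h=g$ and $h=\cU\cK g$ gives
\[
\|g-\cK g\|\le\sqrt{2\gamma},\qquad \|g-g^-\|\le2\sqrt{2\gamma}.
\]
By \eqref{eqn_kernel} we have $|\cK g|\le1+\delta$, while $\|\cK g\|\ge1-\gamma$. Therefore $\mu\{|g|<\frac12\}\le C(\gamma+\delta)$.

The functions $\cK f$ and $\cK\cU\cK g$ have Lipschitz norm $O(\delta^{-3})$. Integrating \eqref{eqn_dtau} along the images of a curve of $\Gamma^s$, we find that any two points $z,z'$ on that curve satisfy
\[
g(z')=\exp\Big(-i\omega\int_z^{z'}p\,ds\Big)\,g(z)+O(\delta^{-5}\vartheta^m).
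\]
The same identity holds for $g^-$ along the curves of $\Gamma^u$. Go around the quadrilateral of Lemma~\ref{lem_quad} from its first vertex $z$, switching between $g$ and $g^-$ at each vertex. This gives
\[
\EE\,|(1-e^{i\omega\mathcal A})\,g(z)|^2\le C\gamma+\delta^4.
\]
As $\mathcal A$ is bounded and has a bounded density, $|1-e^{i\omega\mathcal A}|\ge c\min(1,|\omega|)$ with probability at least $\frac12$. If $\gamma$ is below a fixed small constant, then $|g(z)|\ge\frac12$ with probability at least $\frac34$. In either case $\gamma\ge c\min(1,\omega^2)$.
\end{proof}

\begin{lemma}[Equidistribution of collisions]
\label{lem_equi}
Fix $\alpha>0$. As $\delta\to0$, uniformly over Borel sets $A\subset\cM$ and intervals $I\subset[\delta^{-\alpha},\delta^{-1}]$,
\[
\EE\,\#\{k: z_k\in A,\ t_k\in I\}\le(1+o(1))\,\mu(A)\,\frac{|I|+2\delta}{\bar\tau}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth probability density supported in $[-1,1]$, and write $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$. We show that, for bounded $f\ge0$ and $t$ within $\delta$ of $I$,
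\begin{equation}
\label{eqn_renewal}
\sum_k\EE\big[f(z_k)\chi_\delta(t_k-t)\big]=\mu(f)\big(\bar\tau^{-1}+o(1)\big).
\end{equation}
The lemma follows by integrating in $t$. By (B1), all $k$ with $t/2\le t_k\le2t$ lie in an interval $[t/C,Ct]$. We restrict all sums to that interval.

Put $w=t^{1/4}$. Let $\varphi$ be a real Schwartz function whose Fourier transform equals $1$ on $[-1,1]$, and put $\phi=\chi_\delta*\varphi_w$. The Fourier transform of $\chi_\delta-\phi$ is bounded and vanishes for $|\omega|\le1/w$. Its modulus has integral $O(\delta^{10})$ over $|\omega|\ge\delta^{-2}$.

Write $k=k_0+jm+r$ with $0\le r<m$. Then
\[
\big|\EE[f(z_k)e^{i\omega t_k}]\big|=\big|\cK(\cU\cK)^jU_\omega^rf\big|(\cF^{k_0}z_0).
\]
By \eqref{eqn_kernel} this is at most $2\mu(f)$ for all $\omega$. For $1/w\le|\omega|\le\delta^{-2}$, regard the outer factors $\cK$ as maps $L^1\to L^2$ and $L^2\to L^\infty$, and apply Lemma~\ref{lem_contraction} in between. This gives the bound $C\delta^{-2}\mu(f)\exp(-c\sqrt t/m)$. Hence we may replace $\chi_\delta$ by $\phi$ in \eqref{eqn_renewal}.

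We have $\int\phi=1$ and $|\phi(u)|+w|\phi'(u)|\le Cw^{-1}(1+|u|/w)^{-10}$. Given the orbit up to collision $k-3m$, the point $z_k$ has density $1+O(\delta)$, by \eqref{eqn_kernel}. Also $|t_k-t_{k-3m}|\le3m=o(w)$. Using (B1) to sum the errors we obtain
\[
\sum_k\EE\big[f(z_k)\phi(t_k-t)\big]=\mu(f)\Big(\sum_k\EE\,\phi(t_{k-3m}-t)+o(1)\Big).
\]
For $f=\tau$ the left side is the mean of a Riemann sum for $\int\phi$, and equals $1+o(1)$. So the sum on the right is $\bar\tau^{-1}+o(1)$.
\end{proof}

\section{Markov approximation}
\label{sect_markov}

Put $\Delta=\epsilon^{-1/4}$. We first show that pair collisions do not come in clusters.

\begin{lemma}[No quick recollisions]
\label{lem_recollision}
Consider the true dynamics under $\PP$. The expected number of pair collisions in $[0,t_*]$ that lie within time $2\Delta$ of another pair collision tends to $0$.
\end{lemma}

\begin{proof}
By \eqref{eqn_flux} the expected number of all pair collisions is bounded. By stationarity it suffices to start from the normalized flux measure just after a collision on a bond $(x,y)$, $y=x+e_i$, and to show that another pair collision within time $2\Delta$ has probability $o(1)$. This measure is bounded by a constant times the following product measure. The pair $(q_x,q_y)$ is uniform on the contact surface, the other positions are uniform in $Q$, and each velocity is uniform in the disk of radius $V$.

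Until the next pair collision the disks move independently. For that collision to occur, two disks must be within $C\epsilon$ of corners. By invariance of the Liouville measure of one particle, a disk other than $x,y$ gets there within time $2\Delta$ with probability $O(\epsilon\Delta)$. It remains to consider a recollision of $x$ and $y$.

With probability $1-o(1)$, we have $(v_y-v_x)\cdot e_i\ge\sqrt\epsilon$, and the ratio of the two speeds lies in $[\epsilon^{1/4},\epsilon^{-1/4}]$. Let $c>0$ be a small constant. As long as both disks have traveled less than $c$, they hit only the arcs adjacent to the facing corners. Such collisions decrease $v_x\cdot e_i$ and increase $v_y\cdot e_i$. A recollision requires $(v_y-v_x)\cdot e_i\le C\epsilon$, so none occurs in this period.

After this period both disks have traveled at least $c\,\epsilon^{1/4}$. Fix the initial positions and directions, and with them the two paths. By (B1), the values of arc length at which a path is within $C\epsilon$ of a corner form $O(\Delta)$ intervals of length $O(\epsilon)$. A simultaneous visit to a given pair of intervals confines $\log(|v_x|/|v_y|)$ to an interval of length $O(\epsilon^{3/4})$. This logarithm has a bounded density. So the probability of a recollision is $O(\Delta^2\epsilon^{3/4})+o(1)=o(1)$.
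\end{proof}

\begin{theorem}[Rare interaction limit]
\label{thm_rare}
Fix $N$ and start the disks from \eqref{eqn_initial}. As $\epsilon\to0$, the process $t\mapsto(E_x(t/\lambda_\epsilon))_{x\in\Lambda}$ converges in distribution, in the Skorokhod topology, to the exchange process. The expected net energy passed across a bond up to a given rescaled time converges to its value for the exchange process.
\end{theorem}

\begin{proof}
We first start from $\PP$ and use the coupling of Lemma~\ref{lem_shadow}. Consider the time blocks $[j\Delta,(j+1)\Delta)$ contained in $[0,t_*]$. Let $E^j$ be the energies of the kicked dynamics at time $j\Delta$, and let $\mathfrak F_j$ be its history up to that time.

The \emph{mark} of a pair collision is the triple $(b,\theta,\theta')$ formed by its bond and the angles of the two incoming velocities with that bond. Let $\cR(E,\cdot)$ be the measure $(u_x-u_y)_+\,d\theta\,d\theta'/4\pi^2$ on marks, and let $|\cR(E)|$ be its total mass. Call block $j$ marked if all speeds at time $j\Delta$ are at least $\epsilon^{1/16}$, the block contains a pair collision of the kicked dynamics, and the first such collision occurs after time $j\Delta+\epsilon^{-1/8}$. The mark of that collision is the mark of the block. Let $P_j(B)$ be the probability, given $\mathfrak F_j$, that block $j$ has a mark in the set $B$. We claim that, uniformly in $j$, $B$ and the history,
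\begin{equation}
\label{eqn_upper}
P_j(B)\le\lambda_\epsilon\Delta\,\big(\cR(E^j,B)+o(1)\big).
\end{equation}

Until the first pair collision in the block, the disks follow independent kicked orbits. Fix a bond $(x,y)$. Let $(z_k,t_k)$ and $(z'_l,t'_l)$ be the wall collisions of the two orbits, with $t_k$ and $t'_l$ measured as arc length from time $j\Delta$. The probability in question is at most the expected number of pairs $(k,l)$ whose flights come into contact, with a mark in $B$, during the admissible part of the block.

All arc lengths involved lie in $[\epsilon^{-1/17},\delta^{-1}]$, so Lemma~\ref{lem_equi} applies. The mark is a function of $(z_k,z'_l)$. Given $z_k,z'_l,t_k$, contact is a semi-algebraic condition of bounded degree on $t'_l$. It thus confines $t'_l$ to a bounded number of intervals, and their total length $\ell(z_k,z'_l)$ does not depend on $t_k$. Also $t_k$ lies in an interval of length at most $|v_x|\Delta$. Apply Lemma~\ref{lem_equi} to the second orbit and then to the first. This bounds the expected number of pairs by
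\[
(1+o(1))\,\frac{|v_x|\Delta}{\bar\tau^2}\iint 1_B\,\ell(z,z')\,\mu(dz)\,\mu(dz')+O(\delta\Delta).
\]
For a stationary billiard flow, the intensity of $(z_k,t_k)$ is exactly $\mu(dz)\,dt/\bar\tau$. So the main term is $\Delta$ times the stationary flux into contact with marks in $B$. Now \eqref{eqn_flux} gives \eqref{eqn_upper}.

Next we show that \eqref{eqn_upper} is an equality on average. Call a pair collision of the true dynamics exceptional if one of the following holds:
\begin{itemize}
\item it lies within $2\Delta$ of another pair collision or of $t_*$;
\item it lies within $2\epsilon^{-1/8}$ of an end of a block;
\item some speed just before it is less than $2\epsilon^{1/16}$.
\end{itemize}
By stationarity, \eqref{eqn_flux} and Lemma~\ref{lem_recollision}, the expected number of exceptional collisions is $o(1)$. The expected number of all pair collisions is $\bar t\,\EE|\cR(E^0)|+o(1)$.

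When the coupling succeeds, each non-exceptional collision produces its own marked block. There are never more than $t_*$ such collisions, so the failure of the coupling contributes $O(t_*\epsilon^5)=o(1)$. By stationarity and the coupling, $\EE|\cR(E^j)|=\EE|\cR(E^0)|+o(1)$ uniformly in $j$. Hence the expected number of marked blocks is at least $\sum_j\lambda_\epsilon\Delta\,\EE|\cR(E^j)|-o(1)$. Together with \eqref{eqn_upper} this yields
\begin{equation}
\label{eqn_tv}
\sum_j\EE\,\big\|P_j-\lambda_\epsilon\Delta\,\cR(E^j,\cdot)\big\|_{\rm TV}\longrightarrow0.
\end{equation}

With probability $1-o(1)$ the coupling succeeds and no collision is exceptional. Then $E^{j+1}=E^j$ for unmarked blocks, and $E^{j+1}=(E^j)^{b,\xi}+O(\epsilon)$ for marked ones, with $\xi$ computed from the mark as in \eqref{eqn_generator}. Assign to $E^j$ the rescaled time $j\lambda_\epsilon\Delta$. The Skorokhod distance between this process and the true rescaled energies tends to $0$ in probability. By \eqref{eqn_upper} the process is tight.

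For $f\in C^1$, \eqref{eqn_tv} shows that $f(E^j)-\lambda_\epsilon\Delta\sum_{i<j}Lf(E^i)$ differs from an $L^2$--bounded martingale by a term that tends to $0$ in probability, uniformly in $j$. So every limit point solves the martingale problem for $L$. On the compact set $\{\sum_xE_x\le V^2/2\}$ the operator $L$ is bounded and preserves continuity. This martingale problem therefore has a unique solution \cite{EK}, which proves convergence under $\PP$. Integrating $\xi$ against the measures in \eqref{eqn_tv} gives the convergence of the expected transfers, also when they are weighted by a continuous function of $E^0$.

On $\{|v|\le V\}$ the density of \eqref{eqn_initial} with respect to $\PP$ is a continuous function of the energies that does not depend on $\epsilon$. On $\{|v|>V\}$, the measure \eqref{eqn_initial} is bounded by a constant times the invariant Gibbs measure at temperature $T_+$. So by \eqref{eqn_flux} the probability of this set, and its contribution to the expected transfers, vanish as $V\to\infty$, uniformly in $\epsilon$.
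\end{proof}

\section{Monotonicity and local equilibrium}
\label{sect_monotone}

From now on we study the exchange process, and constants do not depend on $N$. We denote by $E(t)$ the process with generator $N^2L$, started from independent exponential energies with means $T_0(x/N)$.

Let $\pi_T$ be the product of exponential laws of mean $T$, with expectation $\langle\cdot\rangle_T$. For two sites put $S_{xy}=E_x+E_y$, and let $\Pi_{xy}$ be the operator that averages over a uniform redistribution of $S_{xy}$ between $x$ and $y$. Under every $\pi_T$, this is the conditional expectation given $S_{xy}$ and the remaining energies. Translations act by $\sigma_xf(E)=f((E_{x+y})_y)$.

\begin{lemma}[Maximum principle]
\label{lem_monotone}
The operator $L_b$ is symmetric with respect to the uniform distribution of $S_b$ on the bond, and for each value of $S_b$
\begin{equation}
\label{eqn_elliptic}
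c\sqrt{S_b}\,(1-\Pi_b)\le-L_b\le C\sqrt{S_b}\,(1-\Pi_b)
\end{equation}
as quadratic forms. The exchange process preserves the coordinatewise order. In particular, for all $t\ge0$, the law of $E(t)$ lies between $\pi_{T_-}$ and $\pi_{T_+}$ in the sense of stochastic domination.
\end{lemma}

\begin{proof}
The average of $(u_x-u_y)_+$ over the signs of $u_x$ and $u_y$ is $\frac12\max(|u_x|,|u_y|)$. Energy passes from $x$ to $y$ when $|u_x|>|u_y|$. For these jumps reduce $\theta$ to $(0,\frac\pi2)$, and substitute $r=\sqrt{E_x}\sin\theta$ and $B=\cos^2\theta'$. Then $B$ has the arcsine law, and
\[
\tfrac12|u_x|\,\tfrac2\pi\,d\theta=\tfrac{\sqrt2}\pi\,dr,\qquad \xi=E_x-r^2-BE_y.
\]
In these variables the intensity does not depend on the energies. So we may attach to each oriented bond $(x,y)$ a Poisson process of pairs $(r,B)\in(0,\infty)\times(0,1)$, and at each of its points pass the energy $(E_x-r^2-BE_y)_+$ from $x$ to $y$. Only points with $r^2$ below the total energy have an effect. The new energies are
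\begin{equation}
\label{eqn_update}
\min\big(E_x,\ r^2+BE_y\big)\quad\text{and}\quad\max\big(E_y,\ E_x+(1-B)E_y-r^2\big).
\end{equation}
Both are nondecreasing in $(E_x,E_y)$, so order is preserved.

By \eqref{eqn_update}, the energy $E_x$ jumps down to $e$ with rate density
\[
w(e,E_y)=\frac1{\sqrt2\,\pi^2}\int_0^{\min(e,E_y)}\frac{du}{\sqrt{u(e-u)(E_y-u)}}\ \ge\ \frac1{\pi\sqrt{2S_b}}.
\]
The reverse jump has density $w(E_y,e)=w(e,E_y)$. This proves the symmetry and the lower bound in \eqref{eqn_elliptic}. The upper bound holds because the total rate is at most $\sqrt{S_b/2}$. In particular the measures $\pi_{T_\pm}$ are invariant, and the initial law lies between them.
\end{proof}

Call a function \emph{tame} if it depends on finitely many energies, is continuous, and has polynomial growth. The operators $L_b$ and $\Pi_b$ preserve this class. By Lemma~\ref{lem_monotone}, all moments of $E_x(t)$ and the third moment of $S_{xy}(t)^{-1/2}$ are bounded uniformly in $N,t,x,y$. So tame functions are uniformly integrable, even after multiplication by $S_b^{-1/2}$.

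Let $f_t$ be the density of $E(t)$ with respect to $\pi_{T_+}$, and define
\[
\cD_{xy}(t)=\big\langle\sqrt{S_{xy}}\,\big((1-\Pi_{xy})\sqrt{f_t}\big)^2\big\rangle_{T_+}.
\]
The relative entropy of $f_0$ is $O(N^d)$. The entropy production bound for reversible jump processes \cite[Appendix~1]{KL} and \eqref{eqn_elliptic} give
\begin{equation}
\label{eqn_entropy}
\int_0^\infty\sum_b\cD_b(t)\,dt\le CN^{d-2}.
\end{equation}
If $\Pi_{xy}r=0$, then $\langle rf\rangle=\langle r(\sqrt f-\Pi_{xy}\sqrt f)(\sqrt f+\Pi_{xy}\sqrt f)\rangle$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eqn_cs}
|\EE\,r(E(t))|^2\le2\,\cD_{xy}(t)\;\EE\,W_r(E(t)),\qquad
W_r=\frac{r^2+\Pi_{xy}r^2}{\sqrt{S_{xy}}}.
\end{equation}

The next estimate is a moving particle lemma of the kind used in \cite{Sa1}.

\begin{lemma}[Distant pairs]
\label{lem_moving}
If $x,y$ are joined by a self-avoiding path of $\ell$ bonds, then $\cD_{xy}\le C\ell\sum_b\cD_b$, where the sum is over the path. Consequently, for $z\ne0$,
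\[
N^{-d}\sum_x\int_0^\infty\cD_{x,x+z}\,dt\le C\,|z|^2/N^2.
\]
\end{lemma}

\begin{proof}
Put $g=\sqrt{f_t}$ and $S=S_{xy}$. Let $E$ have law $\pi_{T_+}$, and let $E'$ arise from $E$ by redistributing $S$ uniformly. Then $2\cD_{xy}$ is the mean of $\sqrt S\,(g(E)-g(E'))^2$. For given $S$, the sets $\{E_x\ge S/3\}$ and $\{E_y\ge S/3\}$ cover all cases and overlap in a third of them. So it suffices to bound the contribution of pairs $E,E'$ that lie in the same set, say the first.

Carry $E_x$ along the path to the neighbor of $y$ by transpositions, redistribute there, and carry $E'_x$ back. This leads from $E$ to $E'$ in $2\ell-1$ steps, through configurations that each have law $\pi_{T_+}$. Each step takes place on one bond $b$, with $S_b\ge S/3$, and leaves $\Pi_bg$ unchanged. The Cauchy--Schwarz inequality gives the first claim, and \eqref{eqn_entropy} gives the second.
\end{proof}

\begin{lemma}[Local equilibrium]
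\label{lem_local}
Fix $t>0$. Let $s$ be uniform in $[0,t]$, let $x$ be uniform in $\Lambda$, and let $z\in\Lambda$ be random with $|z|\to\infty$ and $|z|/N\to0$ in probability. Suppose they are independent of each other and of the process. Then the laws of
\[
\big(s,\ x/N,\ (E_{x+y}(s))_{y\in\Z^d},\ (E_{x+z+y}(s))_{y\in\Z^d}\big)
\]
are tight. Under any limit point there is a random variable $\Theta\in[T_-,T_+]$ such that, given $\Theta$ and the first two components, all energies of both families are independent and exponential with mean $\Theta$.
\end{lemma}

\begin{proof}
Tightness follows from the moment bounds. Let $g$ be a bounded continuous function of finitely many energies of the two families. Let $\Pi$ be the redistribution operator for any two of the sites, in the same family or not. Apply \eqref{eqn_cs} to $r=(1-\Pi)g$, and use Lemma~\ref{lem_moving}. It follows that the limit law, given the first two components, is invariant under $\Pi$.

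Attach to each energy a vector in $\R^2$ of length $\sqrt{2E}$ with an independent uniform direction. The law of these vectors is then invariant under the rotations of $\R^4$ acting on any two of them. Hence it is invariant under all rotations of finitely many coordinates. By the theorem of Schoenberg and Freedman \cite[Chapter~1]{Ka}, such a law is a mixture of laws of independent, identically distributed centered Gaussians. Their variance is $\Theta$. The bounds on $\Theta$ follow from Lemma~\ref{lem_monotone} and the law of large numbers.
\end{proof}

\section{Decomposition of the current}
\label{sect_current}

In this section we work on $\Z^d$. We write $\langle\cdot\rangle=\langle\cdot\rangle_1$ and $b_i=(0,e_i)$. The mean current across $b_i$ is $j_i=L_{b_i}E_{e_i}$. We compare it with the gradient of
\[
h(E)=\frac{8}{9\sqrt\pi}\,E^{3/2},\qquad\text{for which}\quad\langle h(E_0)\rangle_T=\tfrac23\,T^{3/2}.
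\]

A \emph{form} is a vector $\omega=(\omega_1,\dots,\omega_d)$ of functions with $\Pi_{b_i}\omega_i=0$. We put $\omega_{b_i+x}=\sigma_x\omega_i$. For $s\in\{-\frac12,0,\frac12\}$ let $\cH_s$ be the Hilbert space of forms with norm $\|\omega\|_s^2=\sum_i\langle S_{b_i}^s\omega_i^2\rangle$. The spaces $\cH_{\pm1/2}$ are dual to each other under $(\omega,\omega')=\sum_i\langle\omega_i\omega'_i\rangle$. By \eqref{eqn_elliptic}, the symmetric operator $(A\omega)_i=-L_{b_i}\omega_i$ is bounded from $\cH_{1/2}$ to $\cH_{-1/2}$, and $(\omega,A\omega)\ge c\|\omega\|_{1/2}^2$.

For a polynomial $g$ in finitely many energies, and for $1\le k\le d$, define the forms
\[
(\nabla g)_i=\sum_x(1-\Pi_{b_i})\,\sigma_xg,\qquad \chi^k_i=\tfrac12\,\delta_{ik}\,(E_{e_i}-E_0).
\]
Let $\cE$ be their span. The conductivity at unit temperature is
\begin{equation}
\label{eqn_kappa}
\kappa=\inf_g\ \big(\chi^1+\nabla g,\ A(\chi^1+\nabla g)\big),
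\end{equation}
which is the Green--Kubo formula in the variational form of \cite{Sp,V}.

A \emph{chain} is a finite family $r=(r_b)$ of tame functions with $\Pi_br_b=0$. It defines the form $[r]_i=\sum_x\sigma_{-x}r_{b_i+x}$. A \emph{cycle} is a chain of polynomials with $\sum_br_b=0$. Let $\cC$ be the space of forms $[r]$ of cycles.

\begin{lemma}[Closed forms]
\label{lem_closed}
If $\omega\in\cH_{1/2}$ annihilates $\cC$, then $\omega$ lies in the closure of $\cE$ in $\cH_{1/2}$.
\end{lemma}

\begin{proof}
Let $P_0,P_1,\dots$ be the Laguerre polynomials. The products $P_k=\prod_xP_{k_x}(E_x)$, for finitely supported $k\colon\Z^d\to\{0,1,\dots\}$, form an orthonormal basis of $L^2(\pi_1)$. We think of $k$ as a configuration of $|k|=\sum_xk_x$ particles. Its $b$--class consists of the configurations obtained by rearranging the particles on the bond $b$. The Laguerre addition formula states that the sums $\sum_{i+j=n}P_i(E)P_j(E')$ are the orthogonal polynomials in $E+E'$. Hence $\Pi_bP_k$ is the average of $P_{k'}$ over the $b$--class of $k$.

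\emph{Reduction to a fixed degree.} Let $f^{(n)}=\sum_{|k|=n}\langle fP_k\rangle P_k$, and write $S=S_b$. For a product $P=P_iP_j$ of Laguerre polynomials on the two sites of $b$ we have $\langle SP^2\rangle=2(i+j+1)$. We also have $\langle S^{-1/2}P^2\rangle\le2$, because $|P_i(E)|\le e^{E/2}$. Expanding in the two variables of $b$ gives $\|f^{(n)}\|_{\pm1/2}\le C(n+1)^2\|f^{(n)}\|_0$. By duality,
\begin{equation}
\label{eqn_degree}
\|f^{(n)}\|_{1/2}\le C(n+1)^2\|f^{(n)}\|_0\le C(n+1)^4\|f\|_{1/2}.
\end{equation}
So $M_tf=\sum_nt^{2n}f^{(n)}$ converges in the weighted norm for $\frac12\le t<1$.

Write $E_x=\frac12|v_x|^2$ with independent standard Gaussian vectors $v_x\in\R^2$. Then $M_t$ is the Ornstein--Uhlenbeck operator $M_tf(v)=\EE f(tv+\sqrt{1-t^2}\,v')$, where $v'$ is an independent copy of $v$. It is a symmetric Markov operator. Let $w\in\R^4$ be the pair of vectors on $b$, so that $|w|=\sqrt{2S}$, and put $\phi=\min(1,|w|)$. Since $1/|w|$ is superharmonic, $M_t(1/\phi)\le3/\phi$. Moreover $|w|/\phi=\max(1,|w|)$ satisfies $M_t(|w|/\phi)\le C|w|/\phi$. From $(M_tf)^2\le M_t(f^2\phi)\,M_t(1/\phi)$ we get
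\[
\big\langle|w|(M_tf)^2\big\rangle\le3\big\langle f^2\phi\,M_t(|w|/\phi)\big\rangle\le C\big\langle|w|f^2\big\rangle.
\]
Thus the operators $M_t$ are uniformly bounded in the weighted norm. Polynomials are dense, so $M_t\omega\to\omega$ in $\cH_{1/2}$ as $t\to1$. It remains to show that each $\omega^{(n)}$ lies in the closure of $\cE$.

\emph{Fixed degree.} Clearly $\omega^{(0)}=0$. Let $n\ge1$ and put $\hat\omega_b(k)=\langle\omega_bP_k\rangle$ for $|k|=n$. If $k,k'$ lie in one $b$--class, then $\Pi_b(P_k-P_{k'})=0$. So a closed loop of such moves gives a cycle. Since $\omega$ annihilates $\cC$, there is a function $\Psi$ on configurations of $n$ particles with
\[
\hat\omega_b(k)-\hat\omega_b(k')=\Psi(k)-\Psi(k')\quad\text{whenever $k,k'$ lie in one $b$--class.}
\]
As $\Pi_b\omega_b=0$, the function $\hat\omega_b$ equals $\Psi$ minus its average over the $b$--class. The increments of $\Psi$ are translation invariant. Hence translating $k$ by $e_i$ changes $\Psi$ by a constant $a_i$. For $n=1$ this means that $\omega^{(1)}$ is a combination of $\chi^1,\dots,\chi^d$.

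Let $n\ge2$. Label the particles, and consider the graph $\Z^{dn}/\Z^d\cong\Z^{d(n-1)}$ whose edges move one particle by one step. The sum over its edges of the squared increments of $\Psi$ is comparable to $\|\omega^{(n)}\|_0^2$, with constants depending on $n$. It is therefore finite. The number $a_i$ is a sum of $n$ increments, which can be taken arbitrarily far out in this graph. So $a_i=0$, and $\Psi$ is a function on $\Z^{d(n-1)}$ with finite Dirichlet sum.

Every such function is a limit, in the Dirichlet seminorm, of finitely supported ones. Indeed, a function orthogonal to these is harmonic. Its discrete partial derivatives are then harmonic and square summable, and hence vanish. We may symmetrize the approximants in the labels. A finitely supported symmetric function $\Psi'$ corresponds to the form $\nabla g$ with $g=\sum\Psi'(k)P_k$, where $k$ runs over one representative of each translation class. So $\omega^{(n)}$ is a limit in $\cH_0$ of forms $\nabla g$ of degree $n$. By \eqref{eqn_degree} it is also their limit in $\cH_{1/2}$.
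\end{proof}

\begin{lemma}[Approximate gradient condition]
\label{lem_gradient}
We have $0<\kappa\le\pi^{-1/2}$. For each $i$ and $\eta>0$ there are a tame function $g$ and a chain $r$ such that
\begin{equation}
\label{eqn_decomposition}
j_i+\kappa\big(h(E_{e_i})-h(E_0)\big)+Lg=\sum_br_b,
\end{equation}
and $\sum_k\langle S_{b_k}^{-1/2}[r]_k^2\rangle_T\le\eta^2$ for all $T\in[T_-,T_+]$.
\end{lemma}

\begin{proof}
By symmetry take $i=1$. Let $\mathsf h$ be the form with $\mathsf h_k=\delta_{k1}(h(E_{e_1})-h(E_0))$. Then $(\mathsf h,\nabla g)=0$, because the sum over translations telescopes. Also $(\mathsf h,\chi^k)=\delta_{k1}$, because $h(E_0)$ and $E_0$ have covariance $1$. Hence $\|\chi^1+\nabla g\|_{1/2}\ge1/\|\mathsf h\|_{-1/2}$, and so $\kappa>0$. Taking $g=0$ gives, with independent standard Gaussians $u,u'$,
\[
\kappa\le\tfrac18\,\EE\big[(u-u')_+(u^2-u'^2)^2\big]=\pi^{-1/2}.
\]

Let $\omega^*$ be the unique minimizer of $(\omega,A\omega)$ in the closure of the set of forms $\chi^1+\nabla g$. Then $(A\omega^*,\nabla g)=0$ and $(A\omega^*,\chi^1)=\kappa$. If $d=2$, the reflection $x_2\mapsto-x_2$ shows that $(A\omega^*,\chi^2)=0$. So $A\omega^*-\kappa\mathsf h$ annihilates $\cE$. By Lemma~\ref{lem_closed} and the Hahn--Banach theorem, it lies in the closure of $\cC$ in $\cH_{-1/2}$. We can therefore choose a polynomial $g$ and a cycle $z$ such that the chain
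\begin{equation}
\label{eqn_chain}
r_b=L_bg+z_b+1_{\{b=b_1\}}\,(j_1+\kappa\,\mathsf h_1)
\end{equation}
has a form $[r]=-A(\chi^1+\nabla g)+\kappa\mathsf h+[z]$ of arbitrarily small norm in $\cH_{-1/2}$. This proves the claim at $T=1$.

For the other temperatures we use scaling. Take a cube of side $\ell$, not adjacent to any of the finitely many sites and bonds involved in \eqref{eqn_chain}. Let $\bar E$ be the average energy in the cube, truncated to $[T_-,T_+]$. Put
\[
\tilde g=\bar E\,g(E/\bar E),\qquad \tilde z_b=\bar E^{3/2}z_b(E/\bar E),
\]
and define $\tilde r$ from them by \eqref{eqn_chain}. We still have $\Pi_b\tilde z_b=0$ and $\sum_b\tilde z_b=0$, so \eqref{eqn_decomposition} holds for $\tilde g$ and $\tilde r$.

The rates are homogeneous of degree $\frac12$, and $j_1,h$ are homogeneous of degree $\frac32$. So on the original bonds $\tilde r_b=\bar E^{3/2}r_b(E/\bar E)$. Under $\pi_T$ this tends to $T^{3/2}r_b(E/T)$ in the weighted norm as $\ell\to\infty$, uniformly in $T\in[T_-,T_+]$. The only new terms are $L_b\tilde g$ for the $O(\ell^{d-1})$ bonds that leave the cube. Each of them has norm $O(\ell^{-d})$. So the norm of $[\tilde r]$ at temperature $T$ tends uniformly to $T^{5/4}\|[r]\|_{-1/2}$.
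\end{proof}

\section{Macroscopic dynamics}
\label{sect_macro}

We can now replace the current by a gradient.

\begin{lemma}[Replacement of the current]
\label{lem_replacement}
Let $\phi,\tilde\phi$ be functions on $\mathbb T^d$, and let $c$ be a function on $[0,t]$. They may depend on $N$, but are bounded in $C^1$ uniformly in $N$. Put $Y_s=c(s)+N^{-d}\sum_x\tilde\phi(x/N)E_x$. Then, with all energies taken at time $s$,
\[
\lim_{N\to\infty}\int_0^t\EE\Big[Y_s\,N^{1-d}\sum_x\phi(x/N)\,\big(\sigma_xj_i+\kappa\,h(E_{x+e_i})-\kappa\,h(E_x)\big)\Big]\,ds=0.
\]
\end{lemma}

\begin{proof}
Let $u$ be tame with $\Pi_bu=0$, let $c_x$ be bounded numbers, and let $Z$ be a function of time and the energies. By \eqref{eqn_cs} and \eqref{eqn_entropy},
\begin{multline}
\label{eqn_basic}
\Big|\int_0^tN^{1-d}\sum_xc_x\,\EE\big[(\Pi_{b+x}Z)\,\sigma_xu\big]\,ds\Big|^2\\
\le C\int_0^tN^{-d}\sum_x\EE\big[(\Pi_{b+x}Z)^2\,\sigma_xW_u\big]\,ds,
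\end{multline}
where $C$ does not depend on $u$.

Fix $\eta$ and insert \eqref{eqn_decomposition}. Below, $O(\cdot)$ denotes a bound in every $L^p$, which may depend on $\eta$. Put $G=N^{-d}\sum_x\phi(x/N)\sigma_xg$. Both $Y$ and $G$ are $O(1)$. A redistribution on one bond changes $Y$ by $O(N^{-d-1})$ and $G$ by $O(N^{-d})$.

Up to its sign, the term $Lg$ contributes
\[
NY\,LG=N\,L(YG)-NG\,LY+O(N^{-d}).
\]
The generator is $N^2L$, so by Dynkin's formula the first term integrates to $O(1/N)$. In the second term, $N\,LY=N^{-d}\sum_{x,k}c_{x,k}\,\sigma_xj_k$ with bounded coefficients, and $\Pi_{b_k}j_k=0$. Replacing $G$ by $\Pi_{b_k+x}G$ costs $O(N^{-d})$. Then \eqref{eqn_basic} with $Z=G$ bounds what is left by $O(1/N)$.

For the chain we write
\[
N^{1-d}\sum_{x,b}\phi(x/N)\,\sigma_xr_b=N^{1-d}\sum_{x,k}\phi(x/N)\,\sigma_x[r]_k+N^{-d}\sum_{x,b}c_{x,b}\,\sigma_xr_b
\]
with bounded coefficients. In each term we replace $Y$ by its average on the relevant bond, at total cost $O(N^{-d})$. By \eqref{eqn_basic} the second sum then contributes $O(1/N)$.

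For the first sum, note that $|\Pi_bY|\le C(1+N^{-d}\sum_xE_x)$. Outside an event of vanishing probability this is bounded by a constant independent of $\eta$. By Lemma~\ref{lem_local}, uniform integrability and Lemma~\ref{lem_gradient}, the right side of \eqref{eqn_basic} for $u=[r]_k$ has upper limit at most $C\eta^2$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

Let $T(t,u)$ be the solution of \eqref{eqn_heat} on $\mathbb T^d$ with initial value $T_0$. By standard parabolic theory it is smooth and takes values in $[T_-,T_+]$.

\begin{theorem}[Hydrodynamic limit]
\label{thm_hydro}
Let $t>0$, let $\phi$ be continuous on $\mathbb T^d$, and let $f$ be tame. As $N\to\infty$,
\begin{gather*}
N^{-d}\sum_x\phi(x/N)E_x(t)\longrightarrow\int\phi(u)\,T(t,u)\,du\quad\text{in }L^2,\\
\int_0^tN^{-d}\sum_x\phi(x/N)\,\EE\,\sigma_xf(E(s))\,ds\longrightarrow\int_0^t\!\!\int\phi(u)\,\langle f\rangle_{T(s,u)}\,du\,ds.
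\end{gather*}
\end{theorem}

\begin{proof}
Write $T_x=T(s,x/N)$. For $k\in\Z^d$ put
\begin{align*}
Y_k(s)&=N^{-d}\sum_xe^{-2\pi ik\cdot x/N}\big(E_x(s)-T_x\big),\\
Z_k(s)&=N^{-d}\sum_xe^{-2\pi ik\cdot x/N}\big(h(E_x(s))-\tfrac23T_x^{3/2}\big).
\end{align*}
We have $\EE|Y_k(0)|^2\to0$. By conservation of energy, $\EE|Y_0(s)|^2\to0$ uniformly in $s\le t$.

Apply Dynkin's formula to $|Y_k|^2$. The quadratic variation has mean $O(N^{-d})$. In the drift we replace the currents by Lemma~\ref{lem_replacement}, applied to real and imaginary parts, and sum by parts. Since \eqref{eqn_heat} reads $\partial_tT=\kappa\,\nabla^2(\frac23T^{3/2})$, we obtain for fixed $k$
\begin{equation}
\label{eqn_mode}
\EE|Y_k(t)|^2=-8\pi^2\kappa|k|^2\int_0^t\operatorname{Re}\EE\big[\overline{Y_k}\,Z_k\big]\,ds+o(1).
\end{equation}

Let $F(u)=\sum_kw_ke^{2\pi ik\cdot u}\ge0$ be the Fej\'er kernel of order $M$. Let $M\to\infty$ with $N$ so slowly that $M/N\to0$ and that the errors in \eqref{eqn_mode}, summed over the $k$ with $w_k\ne0$, still tend to $0$. Let $z\in\Lambda$ have the law $N^{-d}F(z/N)$, and let $s,x$ be as in Lemma~\ref{lem_local}. The hypotheses of that lemma hold. Multiplying \eqref{eqn_mode} by $w_k/|k|^2$ and summing gives
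\begin{multline*}
\sum_{k\ne0}\frac{w_k}{|k|^2}\,\EE|Y_k(t)|^2\\
=-8\pi^2\kappa\,t\;\EE\Big[\big(E_x(s)-T_x\big)\big(h(E_{x+z}(s))-\tfrac23T_{x+z}^{3/2}\big)\Big]+o(1).
\end{multline*}
Pass to any subsequence along which the laws in Lemma~\ref{lem_local} converge, and let $u$ be the limit of $x/N$. The last expectation tends to
\[
\tfrac23\,\EE\Big[\big(\Theta-T(s,u)\big)\big(\Theta^{3/2}-T(s,u)^{3/2}\big)\Big]\ge0.
\]
The left side is nonnegative, so both sides tend to $0$.

Since $w_k\to1$, it follows that $\EE|Y_k(t)|^2\to0$ for every $k$. This gives the first claim by approximating $\phi$ with trigonometric polynomials. It also follows that $\Theta=T(s,u)$ almost surely under every limit point, which gives the second claim.
\end{proof}

We return to the disks. Let $E^\epsilon_x(t)$ be the kinetic energy of disk $x$ at the physical time $N^2t/\lambda_\epsilon$. Let $J^\epsilon_{x,i}(t)$ be the net energy that this disk has passed to disk $x+e_i$ up to that time.

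\begin{theorem}[Fourier's law for the disks]
\label{thm_main}
Let $\frac12<\rho<\frac1{\sqrt2}$ and $d\in\{1,2\}$, and start the disks from \eqref{eqn_initial}. Let $\kappa$ be given by \eqref{eqn_kappa}, and let $T$ solve \eqref{eqn_heat} with initial value $T_0$. Then for every $t>0$, every smooth $\phi$ on $\mathbb T^d$ and $1\le i\le d$,
\[
\lim_{N\to\infty}\lim_{\epsilon\to0}\ \EE\,\Big|N^{-d}\sum_x\phi(x/N)\,E^\epsilon_x(t)-\int\phi(u)\,T(t,u)\,du\Big|=0
\]
and
\[
\lim_{N\to\infty}\lim_{\epsilon\to0}\ N^{-d-1}\sum_x\phi(x/N)\,\EE\,J^\epsilon_{x,i}(t)=-\int_0^t\!\!\int\phi\;\kappa\sqrt T\,\partial_iT\,du\,ds.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm_rare}, the inner limits are the corresponding quantities for the exchange process. For the first of them we use that the total energy is conserved and has a law independent of $\epsilon$, which gives uniform integrability. The first statement now follows from Theorem~\ref{thm_hydro}.

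The second inner limit equals $\int_0^tN^{1-d}\sum_x\phi(x/N)\,\EE\,\sigma_xj_i(E(s))\,ds$. By Lemma~\ref{lem_replacement} with $Y=1$ and a summation by parts, this is
\[
\kappa\int_0^tN^{-d}\sum_x\partial_i\phi(x/N)\,\EE\,h(E_x(s))\,ds+o(1).
\]
By Theorem~\ref{thm_hydro} it tends to $\frac23\kappa\int_0^t\!\int\partial_i\phi\;T^{3/2}\,du\,ds$. An integration by parts completes the proof.
\end{proof}

Together with the bounds on $\kappa$ in Lemma~\ref{lem_gradient}, this proves Theorem~\ref{thm_intro}.

\section{Conclusion}

In physical time, the conductivity in Theorem~\ref{thm_main} is
\[
\frac{8a^2\epsilon^3}{3|Q|^2}\;\kappa\,\sqrt T.
\]
The geometry of the cell enters only through the first factor, since $\kappa$ depends on $d$ alone. The choice $g=0$ in \eqref{eqn_kappa} replaces $\kappa$ by $\pi^{-1/2}$. The expression then equals the equilibrium frequency of collisions across a bond, which is the value first proposed in \cite{GG1,GG2}. The correction due to nonzero $g$ is the dynamical contribution discussed in \cite{Sa2,GG3}.

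The two limits are taken one after the other. It follows that the heat equation also holds along every sequence $\epsilon_N$ that tends to $0$ fast enough, but we have not quantified this. Fourier's law at a fixed $\epsilon>0$ remains open, and our method does not address it.

Another natural question is to combine conduction with the cooling studied in \cite{G}. Weakly inelastic collisions should add a sink proportional to $T^{3/2}$ to \eqref{eqn_heat}, and the spatially constant solutions would then obey Haff's law. Both Lemma~\ref{lem_shadow} and Lemma~\ref{lem_monotone} use that collisions are elastic, so this would require further arguments.

\end{document}
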